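# Divergence of the method of successive approximations for three-dimensional contact with Coulomb friction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Elastic contact with Coulomb friction is usually computed by solving a sequence of problems with prescribed friction threshold. This iteration is known to converge after discretization, provided that the friction coefficient lies below a bound that vanishes with the mesh size. Whether a small coefficient suffices for the continuous problem has been open. We show that in three dimensions it does not. For every isotropic body with a $C^{1,1}$ contact surface, every sufficiently small friction coefficient, every relaxation parameter and every initial guess, the iteration diverges on an open and dense set of loads. This set contains smooth body forces. We also show that a generic load has a continuum of solutions. Both results come from an abstract theorem on relaxed iterations in Hilbert spaces, applied to the Steklov–Poincaré form of the problem.

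## 1. Introduction

An elastic body $\Omega\subset\mathbb R^3$ resting against a rigid support along $\Gamma\subset\partial\Omega$ is described by the Signorini problem with Coulomb friction,

$$
\left\{\begin{aligned}
-\nabla\cdot\sigma(u)&=f&&\text{in }\Omega,\\
u=0\ \text{ on }\Gamma_D,\qquad \sigma(u)\nu&=0&&\text{on }\Gamma_N,\\
u_\nu\le0,\qquad p\ge0,\qquad pu_\nu&=0&&\text{on }\Gamma,\\
|\sigma_t|\le\mathcal Fp,\qquad \sigma_t\cdot u_t+\mathcal Fp|u_t|&=0&&\text{on }\Gamma.
\end{aligned}\right.\tag{1.1}
$$

Here $\sigma(u)=\lambda(\nabla\cdot u)I+\mu(\nabla u+\nabla u^\top)$ is the stress, $\nu$ is the outer normal and $\mathcal F>0$ is the friction coefficient. On $\Gamma$ we write $u=u_\nu\nu+u_t$ and $\sigma(u)\nu=-p\nu+\sigma_t$. The problem goes back to Duvaut and Lions [6]. Solutions exist for small $\mathcal F$ and sufficiently regular data [7, 17], and in two dimensions for every $\mathcal F$ [2].

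If $p$ is replaced by a given threshold $q\ge0$ in the last line of (1.1), one obtains the convex Tresca problem. The method of successive approximations [18] solves this problem repeatedly and updates the threshold. For finite element discretizations with mesh size $h$, the update is a contraction when $\mathcal F\le ch^{1/2}$; see [11, 16]. The method is a standard component of contact solvers [12], and Dirichlet–Neumann variants are studied in [8, 15]. The bound on $\mathcal F$ gives no information as $h\to0$. We know of no earlier proof or disproof of convergence for the continuous problem with small $\mathcal F$ and general loads.

Little is known about the solution set either. Renard [19] proved uniqueness for those loads that admit a solution whose friction direction is a Sobolev multiplier of moderate norm. Hild [13] gave a planar example with two solutions and large friction, and Ballard [1] gave a counterexample to uniqueness for the quasi-static evolution. These results do not describe what happens for a typical load.

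This paper answers both questions in three dimensions. Given a relaxation parameter $s\in(0,1]$ and an initial threshold $q^0\ge0$, let $u^n$ be the Tresca solution with threshold $q^n$ and let $p^n$ be its contact pressure. The method sets $q^{n+1}=(1-s)q^n+sp^n$. Eliminating the interior of the body turns it into the interface iteration

$$
q^{n+1}=(1-s)q^n+sK_\chi q^n, \tag{1.2}
$$

where $\chi$ is the load reduced to $\Gamma$. We prove that, for all sufficiently small $\mathcal F$ and any fixed $s$ and $q^0$, the sequence $(u^n)$ fails to converge for an open and dense set of loads. This includes the usual frictionless start $q^0=0$. We also prove that a residual set of loads has a continuum of solutions. Density and genericity refer to the dual norm of the energy space. The precise statement is Corollary 5.2.

In studying a relaxed interface iteration locally in a Hilbert space, we follow Engström's analysis of the Dirichlet–Neumann method [9]. There the method is written as a relaxed splitting of Steklov–Poincaré operators. The error is measured by the pairing $\langle G_2\xi-G_2\eta,\xi-\eta\rangle$ of the operator $G_2$ that is inverted in each step. The remainders are bounded by this pairing times the distance to the solution, so they can be absorbed locally. We prove a similar estimate with $G_2$ the subdifferential of the Tresca energy, and we apply it around a two-cycle. Our $G_2$ is not differentiable, so the theorem of [9] does not apply. However, the pairing now contains a term of first order in the error on the stick set, and this term absorbs the remainder. The test functions that we use are nonlinear versions of Renard's multipliers.

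The cycle is built from a tangential displacement with a small, rapid ripple perpendicular to the slip direction. The ripple costs little energy but changes the pressure strongly. It needs two tangential directions, and we make no claim about the planar problem.

Section 2 contains the abstract theorem. Section 3 gives the weak and interface formulations and the pairing estimate. Section 4 constructs the cycle for a half-space, and Section 5 transfers it to $\Omega$ and draws the conclusions. The letters $c$ and $C$ stand for positive constants whose values may vary.

## 2. Abstract theorem on relaxed iterations in Hilbert spaces

Let $H$ be a separable real Hilbert space, $H_+\subset H$ a closed convex cone and $Y$ a Banach space. In this section $B_r$ is the closed ball of radius $r$ about $0$ in $H$, and $U^+=U\cap H_+$. If $x_j\rightharpoonup x$, then expanding the square gives

$$
\limsup\|x_j-x\|\le\limsup\|x_j-y\|\qquad\text{for all }y\in H. \tag{2.1}
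$$

For bounded $U\subset H$, let $\alpha(U)$ be the infimum of all $r$ such that finitely many balls of radius $r$ cover $U$. This number does not change if we add a point or take the closed convex hull, and $\alpha(U+B_r)\le\alpha(U)+r$. Moreover,

$$
\alpha(U)=\sup\{\limsup\|x_j-x\|:\ x_j\in U,\ x_j\rightharpoonup x\}. \tag{2.2}
$$

For "$\ge$", apply (2.1) to a subsequence that realizes the upper limit and lies in one ball of a cover. For "$\le$", take finite-rank orthogonal projections $P_j$ increasing to $I$. Choose $x_j\in U$ with $\|(I-P_j)x_j\|\ge\alpha(U)-1/j$ and pass to a weakly convergent subsequence.

We need two classical results.

- **Darbo's theorem** [4, §9]. Let $K$ be a continuous self-map of a nonempty, closed, bounded and convex set. If $\alpha(K(U))\le\theta\alpha(U)$ for some $\theta<1$ and all subsets $U$, then $K$ has a fixed point.
- **The Banach–Mazur theorem** [14, Theorem 8.33]. Let two players alternately choose a decreasing sequence of nonempty open subsets of $Y$. If the second player can force the intersection to lie in a given set, then that set is residual.

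**Assumption 2.1.** The maps $K_\chi:H_+\to H_+$, $\chi\in Y$, have the following properties.

1. $K_0=0$, $K_{t\chi}(tq)=tK_\chi q$ for $t>0$, and $\|K_\chi q-K_{\chi'}q\|\le C\|\chi-\chi'\|$.
2. If $x_j\rightharpoonup x$ in $H_+$, then $\limsup\|K_\chi x_j-K_\chi x\|\le\frac14\limsup\|x_j-x\|$.

**Definition 2.2.** Let $(\chi_j)$ be bounded in $Y$, and let $(q_j)$ and $(p_j)$ be weakly null sequences in $H_+$. We say that $(\chi_j)$ *locks $(q_j)$ to $(p_j)$ with radius $r>0$* if, for every $\chi\in Y$ and every sequence $x_j\rightharpoonup x$ in $H_+$,

$$
\limsup\|x_j-x-q_j\|\le r\quad\Longrightarrow\quad\limsup\|K_{\chi+\chi_j}x_j-K_\chi x-p_j\|\le r/4 .
$$

The implication then also holds along subsequences, because missing terms can be filled in by $x_j=x+q_j$. By homogeneity, locking is preserved when $\chi_j,q_j,p_j$ and $r$ are multiplied by the same $t>0$.

**Theorem 2.3.** *Let Assumption 2.1 hold. Then every $K_\chi$ has a fixed point. Suppose further that $(\chi_j)$ is bounded, $r>0$, and $(p_j^\pm)$ are weakly null sequences in $H_+$ with $\liminf\|p_j^+-p_j^-\|>2r$. All locks below have radius $r$.*

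*(a) Let $s\in(0,1]$. Suppose that there are sequences $(q_j^\pm)$ and $(p_j^*)$ such that*

- *$(1-s)q_j^\pm+sp_j^\pm=q_j^\mp$;*
- *$(\chi_j)$ locks $(0)$ to $(p_j^*)$;*
- *$(\chi_j)$ locks $\bigl(q_j^\pm+\vartheta(sp_j^*-q_j^+)\bigr)$ to $(p_j^\pm)$ for every $\vartheta\in[0,1]$.*

*Then for each $q^0\in H_+$ there is an open dense set of $\chi\in Y$ with the following property. The sequence $p^n=K_\chi q^n$ generated by (1.2) has no weak limit, and $\inf_{n\ge1}\|p^{n+1}-p^n\|>0$.*

*(b) Suppose that $(\chi_j)$ locks $(p_j^\pm)$ to $(p_j^\pm)$. Then for each $\ell\in\mathbb N$ there is an open dense set of $\chi$ for which $K_\chi$ has at least $\ell$ fixed points. For a residual set of $\chi$, the set of fixed points has the cardinality of the continuum.*

*Proof.* By Assumption 2.1, $K_\chi$ is continuous and has bounded range. By (2.1) and (2.2), we have $\alpha(K_\chi(U))\le\alpha(U)/4$ for bounded $U\subset H_+$. In particular, the set of fixed points is compact.

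Call a closed, bounded and convex set $U$ a *trap* for $\chi$ with margin $\delta>0$ if

$$U^+\ne\emptyset\quad\text{and}\quad K_\chi(U^+)+B_\delta\subset U.$$

A trap for $\chi$ is also a trap for all nearby loads, and it contains a fixed point by Darbo's theorem. Every sufficiently large ball is a trap, which proves the first claim.

*Step 1: small traps.* Let $U$ be a trap with margin $\delta\ge r$, and let $q^0\in H_+$ satisfy $q^0+B_\delta\subset U$. Define

$$
U_0=U,\qquad U_{i+1}=\overline{\operatorname{conv}}\bigl(\{q^0\}\cup K_\chi(U_i^+)\bigr)+B_{r/2}.
$$

These sets are convex and weakly compact. We have $U_1+B_{\delta/2}\subset U$, so they decrease by induction. Also $\alpha(U_{i+1})\le\alpha(U_i)/4+r/2$. Hence, for large $i$, the set $D=U_i$ is a trap with margin $r/2$ such that

$$
q^0\in D,\qquad\alpha(D)\le r,\qquad D+B_{\delta/2}\subset U .
$$

*Step 2: translated traps.* Suppose that $(\chi_j)$ locks $(q_j+\vartheta z_j)$ to $(p_j)$ for every $\vartheta\in[0,1]$. We claim that, for large $j$,

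$$
K_{\chi+\chi_j}\bigl((D+q_j+[0,1]z_j)^+\bigr)+B_{r/8}\subset D+p_j. \tag{2.3}
$$

If not, there are violating points $x_j=y_j+q_j+\vartheta_jz_j\in H_+$ along a subsequence, with $y_j\in D$. We may assume that $\vartheta_j\to\vartheta$ and $y_j\rightharpoonup x\in D$. Then $x_j\rightharpoonup x$, so $x\in D^+$. By (2.2),

$$\limsup\|x_j-x-q_j-\vartheta z_j\|\le r.$$

Locking gives $K_{\chi+\chi_j}x_j-p_j\in K_\chi x+B_{3r/8}$ for large $j$. Since $K_\chi x+B_{r/2}\subset D$, this is a contradiction.

Next, the sets $D+p_j^+$ and $D+p_j^-$ are disjoint for large $j$. Otherwise $y_j^++p_j^+=y_j^-+p_j^-$ along a subsequence, with $y_j^\pm\in D$ weakly convergent. The two weak limits agree, so (2.2) gives $\limsup\|p_j^+-p_j^-\|\le2r$ along this subsequence. This contradicts the hypothesis. Being disjoint and weakly compact, the two sets have positive distance.

*Step 3: proof of (a).* Fix $\chi$ and $q^0$. After multiplying all sequences and $r$ by a small factor, we may assume that $r\le1$ and that $\sup\|\chi_j\|$ is as small as we wish. Apply Step 1 to a large ball with $\delta=1$, and put $z_j=sp_j^*-q_j^+$. Fix a large $j$. By (2.3), every $\chi'$ sufficiently close to $\chi+\chi_j$ satisfies

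$$
K_{\chi'}(D^+)\subset D+p_j^*,\qquad K_{\chi'}\bigl((D+q_j^\pm+[0,1]z_j)^+\bigr)\subset D+p_j^\pm .
$$

Run (1.2) with the load $\chi'$. Since $D$ is convex and contains $q^0$, we get $q^1\in D+sp_j^*=D+q_j^++z_j$. By induction, for $n\ge1$,

$$
q^n\in D+q_j^\pm+(1-s)^{n-1}z_j,\qquad p^n\in D+p_j^\pm ,
$$

with the upper sign for odd $n$ and the lower sign for even $n$. Thus $p^n$ alternates between two weakly closed sets at positive distance. This holds on an open set of loads that comes arbitrarily close to $\chi$.

*Step 4: proof of (b).* Let $U$ be a trap for $\chi$ with margin $\delta$, and take $q^0\in K_\chi(U^+)$. Rescale so that $r\le\delta$, $\|p_j^\pm\|\le\delta/2$ and $\sup\|\chi_j\|$ is as small as we wish. By Steps 1 and 2, the sets $D+p_j^\pm$ are disjoint traps for $\chi+\chi_j$ when $j$ is large, and both lie in $U$. The same scale and index can be used for finitely many traps at once. Repeating the splitting gives $2^\ell$ disjoint traps for a load arbitrarily close to $\chi$, and they persist in a neighbourhood of that load.

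In the Banach–Mazur game, let the second player split all current traps at each move. The player then chooses an open set on which all the new sets are traps. A load in the intersection has a binary tree of nested traps, each of which meets the compact set of fixed points. Every branch therefore contains a fixed point, and different branches give different points. ∎

## 3. Weak formulation and the Steklov–Poincaré operator

**Assumption 3.1.** The set $\Omega\subset\mathbb R^3$ is a bounded Lipschitz domain. The sets $\Gamma_D$ and $\Gamma$ are disjoint, nonempty and relatively open in $\partial\Omega$, and $\Gamma_N$ is the rest of the boundary. The surface $\Gamma$ is of class $C^{1,1}$, and $\nu|_\Gamma$ has a Lipschitz extension to $\overline\Omega$. The Lamé constants satisfy $\mu>0$ and $3\lambda+2\mu>0$.

We place the origin on $\Gamma$. Let $V_0$ be the space of $H^1(\Omega)$ functions that vanish on $\Gamma_D$, with norm $\|\nabla\cdot\|_{L^2}$. Let $W$ be its space of traces on $\Gamma$, with the quotient norm. Put $V=V_0^3$ and $\Lambda=W^3$, and let $W_+^*$ be the cone of nonnegative functionals on $W$. The maps $\xi\mapsto\xi_\nu$, $\xi\mapsto\xi_t$ and $w\mapsto w\nu$ are bounded between these spaces. Moreover, $\|\,|\xi|\,\|_W\le\|\xi\|_\Lambda$.

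The first part of the next lemma is in the spirit of Brezis and Lieb [3].

**Lemma 3.2.** *(a) If $\xi_j\rightharpoonup\xi$ in $\Lambda$, then $\limsup\|\,|\xi_j|-|\xi|\,\|_W\le\limsup\|\xi_j-\xi\|_\Lambda$.*

*(b) Let $\omega:\mathbb R^3\to[0,1]$ be smooth, zero for $|x|\le1$ and one for $|x|\ge2$. If $r_j\to0$, then multiplication by $\omega_j=\omega(\cdot/r_j)$ converges strongly to the identity on $W$ and on $W^*$.*

*Proof.* (a) Let $v_j\rightharpoonup v$ be the extensions of minimal norm. It suffices to treat subsequences that converge almost everywhere. Put $\hat v=v/|v|$, with $\hat v=0$ where $v=0$, and define $\hat v_j$ in the same way. Then

$$
\nabla|v_j|-\nabla|v|=\hat v_j^\top\nabla(v_j-v)+(\hat v_j-\hat v)^\top\nabla v .
$$

Since $\nabla v=0$ almost everywhere on $\{v=0\}$, the last term tends to zero in $L^2$ by dominated convergence.

(b) The norms $\|\nabla\omega_j\|_{L^3}$ are constant. Hence $\|\nabla((1-\omega_j)v)\|_{L^2}$ is at most $C(\|\nabla v\|_{L^2}+\|v\|_{L^6})$, with the last two norms taken over $\Omega\cap\{|x|<2r_j\}$. This gives uniform boundedness and strong convergence on $W$. The statement for $W^*$ follows because $L^2(\Gamma)$ is dense in $W^*$. ∎

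Let $\langle Au,v\rangle=\int_\Omega\sigma(u):\nabla v\,dx$. This form is symmetric, and it is coercive on $V$ by Korn's inequality. For $f\in V^*$ and $q\in W_+^*$, the Tresca problem asks for $u\in V$ with $u_\nu\le0$ and

$$
\langle Au-f,v-u\rangle+\mathcal F\langle q,|v_t|-|u_t|\rangle\ge0\qquad\text{for all }v\in V\text{ with }v_\nu\le0. \tag{3.1}
$$

This is a strictly convex and coercive minimization problem, so it has exactly one solution. Its pressure $p\in W^*$ is defined by $\langle p,v_\nu\rangle=\langle f-Au,v\rangle$ for all $v$ with $v_t=0$ on $\Gamma$. A *weak solution of (1.1)* is a solution of (3.1) with $p=q$.

Let $E:\Lambda\to V$ be the extension of minimal elastic energy. The Steklov–Poincaré operator $S=E^*AE$ is bounded, symmetric and coercive, and the reduced load is $\chi=E^*f$. The solution of (3.1) is $u=E\eta+u_f$, where $u_f$ vanishes on $\Gamma$ and depends only on $f$. By varying the normal and tangential parts of $v$ separately, we see that (3.1) is equivalent to

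$$
\left\{\begin{aligned}
&S\eta+p\nu+\mathcal F\pi=\chi,\\
&\eta_\nu\le0,\qquad p\in W_+^*,\qquad\langle p,\eta_\nu\rangle=0,\\
&\langle\pi,\xi\rangle\le\langle q,|\xi_t|\rangle\ \text{ for all }\xi\in\Lambda,\ \text{ with equality for }\xi=\eta .
\end{aligned}\right.\tag{3.2}
$$

Here $\pi\in\Lambda^*$ and $\langle p\nu,\xi\rangle=\langle p,\xi_\nu\rangle$. Note that $\pi$ annihilates normal fields.

We define $K_\chi q=p$, and take $H=W^*$, $H_+=W^*_+$ and $Y=\Lambda^*$. The method is then (1.2), and weak solutions of (1.1) correspond one-to-one to fixed points of $K_\chi$. The first part of Assumption 2.1 holds. Indeed, (3.2) is positively homogeneous, and the Lipschitz bound follows by subtracting two copies of (3.2) with the same $q$ and testing with the difference of the displacements.

The next theorem is the pairing estimate described in the introduction.

**Theorem 3.3.** *Let Assumption 3.1 hold and let $C_0>0$. There is $\mathcal F_0>0$, depending only on $C_0$ and the body, such that the following holds for $0<\mathcal F<\mathcal F_0$.*

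*Let $r>0$ and $r_j\to0$. Let $\eta_j\in\Lambda$ be tangential, let $p_j,q_j\in L^\infty(\Gamma)$ be nonnegative, and let $\pi_j\in L^\infty(\Gamma)^3$ be tangential. Assume that they are supported in $\{|x|<r_j\}$ and form bounded sequences in $\Lambda$, $W^*$ and $\Lambda^*$, respectively.*

*Suppose that for every tangential $z\in\Lambda$ there is $\psi_j(z)\in W$, supported in the same set, such that*

$$
\psi_j(z)\le|\eta_j+z|-|\eta_j|-|z|, \tag{3.3}
$$

$$
\mathcal D_j(z):=\langle q_j,|z|+\psi_j(z)\rangle-\langle\pi_j,z\rangle\ge0,\qquad\|\psi_j(z)\|_W\le C_0\|z\|_\Lambda+\frac{\mathcal D_j(z)}{2r}. \tag{3.4}
$$

*Then every sequence $(\chi_j)$ with*

$$
\limsup\|\chi_j-S\eta_j-p_j\nu-\mathcal F\pi_j\|_{\Lambda^*}\le\mathcal Fr \tag{3.5}
$$

*locks $(q_j)$ to $(p_j)$ with radius $r$. Moreover, Assumption 2.1 holds.*

*Proof.* Take $\omega_j$ from Lemma 3.2. Since $p_j=(1-\omega_j)p_j$, the sequence $(p_j)$ is weakly null, and so is $(q_j)$.

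Let $\chi$, $x_j$ and $x$ be as in Definition 2.2. Let $(\eta,p,\pi)$ solve (3.2) with load $\chi$ and threshold $x$. Let $(\hat\eta_j,\hat p_j,\hat\pi_j)$ solve it with load $\chi+\chi_j$ and threshold $x_j$. We compare the latter with

$$
\bar\eta_j=\omega_j\eta+\eta_j,\quad\bar p_j=\omega_jp+p_j,\quad\bar\pi_j=\omega_j\pi+\pi_j,\quad\bar q_j=\omega_jx+q_j .
$$

The two equalities in the last two lines of (3.2) remain valid with $\eta$ replaced by $\omega_j^2\eta$. To see this, split $\eta=\omega_j^2\eta+(1-\omega_j^2)\eta$. Each part satisfies the corresponding inequality, and their sum gives equality. It follows that $\langle\bar p_j,(\bar\eta_j)_\nu\rangle=0$ and

$$
\langle\omega_j\pi,\xi\rangle\le\langle\omega_jx,\ |\omega_j\eta_t+\xi_t|-|\omega_j\eta_t|\rangle\qquad\text{for all }\xi\in\Lambda. \tag{3.6}
$$

Put $w_j=\hat\eta_j-\bar\eta_j$, $z_j=(w_j)_t$ and $y_j=x_j-\bar q_j$. The sequence $(w_j)$ is bounded, because the loads are bounded. By Lemma 3.2(b), $y_j\rightharpoonup0$ and $\limsup\|y_j\|\le r$. By the same lemma and (3.5),

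$$
Sw_j+(\hat p_j-\bar p_j)\nu+\mathcal F(\hat\pi_j-\bar\pi_j)=\epsilon_j,\qquad\limsup\|\epsilon_j\|\le\mathcal Fr. \tag{3.7}
$$

We pair (3.7) with $w_j$. The pressure term is nonnegative by complementarity. For the friction term, let

$$\phi_j=|\omega_j\eta_t+z_j|-|\omega_j\eta_t|,\qquad\psi_j=\psi_j(z_j).$$

The functions $\omega_j$ and $\eta_j$ have disjoint supports, so (3.3) gives $|(\hat\eta_j)_t|-|(\bar\eta_j)_t|\ge\phi_j+\psi_j$. Since $x_j\ge0$,

$$
\langle\hat\pi_j,w_j\rangle\ge\langle x_j,\phi_j+\psi_j\rangle=\langle\bar q_j,\phi_j+\psi_j\rangle+\langle y_j,\phi_j+\psi_j\rangle .
$$

We have $\omega_j\psi_j=0$, and $\phi_j=|z_j|$ on the support of $q_j$. Hence (3.6) yields

$$\langle\bar q_j,\phi_j+\psi_j\rangle-\langle\bar\pi_j,w_j\rangle\ge\mathcal D_j(z_j).$$

Together with (3.4), this gives

$$
c\|w_j\|^2+\mathcal F\mathcal D_j(z_j)\le\|\epsilon_j\|\|w_j\|+\mathcal F|\langle y_j,\phi_j\rangle|+\mathcal F\|y_j\|\Bigl(C_0\|z_j\|+\frac{\mathcal D_j(z_j)}{2r}\Bigr).
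$$

For large $j$ we have $\|y_j\|\le2r$, and the last term is absorbed by the left-hand side.

Let $X=\limsup\|w_j\|$. Pass to a subsequence that realizes $X$ and along which $z_j\rightharpoonup z$. Write

$$
\phi_j=\bigl(|\omega_j\eta_t+z_j|-|\eta_t+z|\bigr)+\bigl(|\eta_t+z|-\omega_j|\eta_t|\bigr).
$$

The second bracket converges strongly, so its pairing with $y_j$ tends to zero. By Lemma 3.2 and (2.1), the norm of the first bracket has upper limit at most $\limsup\|z_j\|\le CX$. Therefore $cX^2\le C(1+C_0)\mathcal FrX$.

Testing (3.7) with normal fields now gives

$$\limsup\|\hat p_j-\bar p_j\|\le C(1+C_0)\mathcal Fr,$$

where $C$ depends only on the body. This is at most $r/4$ if $\mathcal F_0$ is small. Since $\omega_jp\to p=K_\chi x$, locking follows.

Finally, take $\eta_j,p_j,q_j,\pi_j,\psi_j$ and $\chi_j$ all zero, with $r>0$ arbitrary. This gives the second part of Assumption 2.1. ∎

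## 4. Contact states for the half-space

In this section $B_R$ is the open disc of radius $R$ in $\mathbb R^2$, and $|D|=(-\Delta)^{1/2}$. Put

$$\gamma=\frac{\lambda+\mu}{\lambda+3\mu}\in(0,1).$$

For $b\in C_c^\infty(\mathbb R^2)^2$, let $v_0$ and $\Phi$ be the Poisson extensions to $\mathbb R^3_+=\{x_3>0\}$ of $(b,0)$ and $-|D|^{-1}\nabla\cdot b$. Then $\partial_3\Phi=\nabla\cdot v_0$. Substitution shows that

$$v=v_0-\gamma x_3\nabla\Phi$$

solves $\nabla\cdot\sigma(v)=0$. It has boundary values $(b,0)$ and satisfies $v\in L^6$ and $\nabla v\in L^2$. Its tangential traction and its pressure are

$$
S_0b=\mu|D|b-\mu\gamma\nabla|D|^{-1}\nabla\cdot b,\qquad N_0b=\mu(1-\gamma)\nabla\cdot b. \tag{4.1}
$$

The symbol of $S_0$ is $\mu|\xi|I+\mu\gamma\,\xi\otimes\xi/|\xi|$, which is positive definite. Away from the origin its kernel is homogeneous of degree $-3$, so $S_0b\in L^{4/3}$. The $(1,1)$ entry of the kernel is

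$$
-\frac{\mu}{2\pi|x|^3}\Bigl(1-\gamma+3\gamma\frac{x_1^2}{|x|^2}\Bigr)<0. \tag{4.2}
$$

For $0<|\kappa|\le1$, define

$$\Theta(a_1,a_2)=\begin{cases}\kappa\operatorname{sgn}(a_1)a_2,&a_1\ne0,\\ |a_2|,&a_1=0.\end{cases}$$

This function is upper semicontinuous. We write $e^\perp$ for the counterclockwise rotation of $e$ by a right angle.

**Lemma 4.1.** *There is $\mathcal F_1\in(0,1]$, depending only on $\lambda$ and $\mu$, with the following property. For $0<\mathcal F<\mathcal F_1$ and $0<|\kappa|\le1$, there are a smooth field $b$ supported in $\overline B_1$ and a smooth unit field $e$ such that $b=|b|e$, $\|e-e_1\|_\infty\operatorname{Lip}(e)\le1$ and*

$$
e\cdot S_0b+\mathcal F\,\Theta(e^\perp\cdot S_0b,\,N_0b)<0\qquad\text{on }\overline B_1. \tag{4.3}
$$

*Moreover, $N_0b$ is not identically zero.*

*Proof.* Fix a smooth $b_0\ge0$ that is positive exactly on $B_1$. Put $(\tau_1,\tau_2)=S_0(b_0e_1)$ and $\tau_3=N_0(b_0e_1)$. By (4.2), $\tau_1\le-c$ for $1<|x|<2$. By continuity there are $\delta_1>0$ and $r_1<1$ such that $\tau_1\le-\delta_1$ for $r_1\le|x|\le1$.

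Consider the $2\pi$-periodic functions

$$
\begin{aligned}
\varphi(y)&=\sin y+\operatorname{sgn}(\kappa)\bigl(\tfrac14\cos y-\tfrac1{12}\cos3y\bigr),\\
P_1&=\mu(1+\gamma)|D|\varphi=\mu(1+\gamma)\sin y\,\bigl(1+\tfrac12\operatorname{sgn}(\kappa)\sin2y\bigr),\\
P_2&=\mu(1-\gamma)\varphi'.
\end{aligned}
$$

The function $P_1$ has the sign of $\sin y$. The mean value of $\operatorname{sgn}(P_1)P_2$ is therefore

$$
\frac{\mu(1-\gamma)}{\pi}\bigl(\varphi(\pi)-\varphi(0)\bigr)=-\operatorname{sgn}(\kappa)\frac{\mu(1-\gamma)}{3\pi}.
$$

For $m\ge0$, set

$$\Theta_m(x,y)=\Theta\bigl(\tau_2(x)+mP_1(y),\,\tau_3(x)+mP_2(y)\bigr).$$

If $m>0$, the first argument vanishes for only finitely many $y$ in a period. Thus the $y$-mean of $\Theta_m/(m|\kappa|)$ depends on $\kappa$ only through its sign. As $m\to\infty$, this mean tends to $-\mu(1-\gamma)/(3\pi)$, uniformly on $\overline B_1$. Hence there is $m_0$, independent of $\kappa$, such that

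- the $y$-mean of $\Theta_m$ is at most $-c|\kappa|m$ for $m\ge m_0$;
- $|\Theta_m|\le C$ for $m\le m_0$.

Choose $\mathcal F_1$ so that $\mathcal F_1C\le\delta_1$. Then choose a function $0\le m\in C_c^\infty(B_1)$ that is sufficiently large on $\overline B_{r_1}$. With these choices,

$$
U(x,y)=\tau_1(x)+\mathcal F\,\Theta_{m(x)}(x,y)
$$

has negative $y$-mean for every $x\in\overline B_1$. It is also bounded and upper semicontinuous, and it is negative for $|x|=1$.

For fixed $x$, the function $U(x,\cdot)$ is a decreasing limit of continuous functions. Hence there is a trigonometric polynomial $R_x$ of mean zero with $U(x,\cdot)+R_x<0$. The same polynomial works at nearby points, and near $|x|=1$ we may take $R_x=0$. A partition of unity gives finitely many $\beta_i\in C_c^\infty(B_1)$ and trigonometric polynomials $\varphi_i$ such that

$$
U(x,y)+\mu\sum_i\beta_i(x)\,|D|\varphi_i(y)<0\qquad\text{on }\overline B_1\times\mathbb R. \tag{4.4}
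$$

For large $k$, define

$$
b=\Bigl(b_0+\frac1k\sum_i\beta_i\,\varphi_i(kx_2)\Bigr)e_1+\frac mk\,\varphi(kx_2)\,e_2 .
$$

Let $e=b/|b|$ in $B_1$ and $e=e_1$ elsewhere. Since $b_0\ge c$ on the supports of $m$ and the $\beta_i$, we have $e-e_1=O(1/k)$ and $\nabla e=O(1)$.

The symbol of $S_0$ is globally Lipschitz and equals $\mu|\xi_2|\operatorname{diag}(1,1+\gamma)$ at $\xi=\xi_2e_2$. Applying it to each Fourier mode of $\varphi$ and $\varphi_i$, we obtain, uniformly in $x$ and with $y=kx_2$,

$$
(S_0b,N_0b)=\Bigl(\tau_1+\mu\sum_i\beta_i|D|\varphi_i(y),\ \ \tau_2+mP_1(y),\ \ \tau_3+mP_2(y)\Bigr)+O(1/k).
$$

By (4.4), the leading term ranges over a compact subset of the open set $\{(a_0,a_1,a_2):a_0+\mathcal F\Theta(a_1,a_2)<0\}$. This proves (4.3) for large $k$.

If $N_0b$ vanished identically, (4.3) would give $\int b\cdot S_0b\,dx<0$, which is impossible. ∎

The next lemma will steer the first iterate into the cycle. It is a Runge-type property of a nonlocal operator, of the kind found in [5, 10].

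**Lemma 4.2.** *The restrictions of $(S_0b,N_0b)$ to $B_3$, for $b\in C_c^\infty(\mathbb R^2)^2$, are dense in $L^2(B_3)^2\times L^2(B_3)$.*

*Proof.* Let $(g,g_3)$ be orthogonal to all of them, and extend it by zero. Then $S_0g=\mu(1-\gamma)\nabla g_3$ in the sense of distributions. Solving for the Fourier transform of $g$ gives

$$
\hat g(t\xi)=i\,\frac{1-\gamma}{1+\gamma}\,\operatorname{sgn}(t)\,\xi\,\hat g_3(t\xi)\qquad\text{for }|\xi|=1,\ t\ne0 .
$$

Both transforms are entire. The identity for $t>0$ therefore continues to $t<0$ without the change of sign. Hence $\hat g_3=0$ and $\hat g=0$. ∎

On $H^{1/2}(\mathbb R^2)$ we use the seminorm

$$[w]^2=\iint\frac{|w(x)-w(y)|^2}{|x-y|^{3}}\,dx\,dy.$$

Recall that $\|w\|_{L^4}\le C[w]$. For a bounded Lipschitz function $m$, splitting the difference of a product gives

$$
[mw]\le\|m\|_\infty[w]+C\bigl(\|m\|_\infty\operatorname{Lip}(m)\bigr)^{1/2}\|w\|_{L^2}. \tag{4.5}
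$$

Fix $\beta_0\in C_c^\infty(B_3)$ with $0\le\beta_0\le1$ and $\beta_0=1$ on $B_2$. The function $x\mapsto\bigl(\int|\beta_0(x)-\beta_0(y)|^2|x-y|^{-3}dy\bigr)^{1/2}$ belongs to $L^4$. The same splitting, Hölder's inequality and scaling therefore give

$$
[\beta_0(\cdot/R)\,w]\le C[w]\qquad\text{for all }R>0. \tag{4.6}
$$

**Lemma 4.3.** *For each $L>0$ there is $C_L$ such that*

$$
[\theta w]\le2[w]+C_L\|\theta w\|_{L^1}
$$

*for all $w\in H^{1/2}$ supported in $\overline B_3$ and all $\theta:\mathbb R^2\to[0,1]$ with $\operatorname{Lip}(\theta)\le L$ and $\theta=1$ outside $B_2$.*

*Proof.* Otherwise there are $\theta_i$ and $w_i$ with $1=[\theta_iw_i]>2[w_i]+i\|\theta_iw_i\|_{L^1}$. Along a subsequence, $\theta_i\to\theta$ uniformly, and $w_i\to w$ weakly in $H^{1/2}$ and strongly in $L^2$. Then $\theta w=0$, so

$$\theta_iw_i=\theta_i(w_i-w)+(\theta_i-\theta)w.$$

By (4.5) and (2.1), we get $1\le\limsup[w_i-w]\le\limsup[w_i]\le1/2$, a contradiction. ∎

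**Theorem 4.4.** *Let $0<\mathcal F<\mathcal F_1$, $0<|\kappa|\le1$ and $0<s\le1$, and take $b$ from Lemma 4.1. For every sufficiently small $\varepsilon>0$ there are compactly supported Lipschitz fields $\eta^\pm,\eta^*$, bounded fields $\pi^\pm$ and bounded nonnegative functions $p^\pm,p^*,q^\pm$, all compactly supported, with the following properties.*

*(a) We have $\eta^+-\eta^-=b$, and $\tilde b:=\eta^*-\eta^+$ is smooth. For some function $\bar q$,*

$$p^\pm=\bar q\pm\tfrac12N_0b,\qquad q^\pm=\bar q\pm\tfrac\kappa2N_0b.$$

*(b) The three functions*

$$S_0b+\mathcal F(\pi^+-\pi^-),\qquad S_0\tilde b-\mathcal F\pi^+,\qquad p^*-p^+-N_0\tilde b$$

*have $L^{4/3}$ norm at most $C\varepsilon$, with $C$ independent of $\varepsilon$.*

*(c) Let $(\eta,\pi,q)$ be $(\eta^*,0,0)$, or $\bigl(\eta^\pm,\pi^\pm,q^\pm+\vartheta(sp^*-q^+)\bigr)$ with $\vartheta\in[0,1]$. Then $q\ge0$. For each $z\in H^{1/2}(\mathbb R^2)^2$ there is $\psi(z)\in H^{1/2}$, supported in a disc independent of $z$, such that*

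$$\psi(z)\le|\eta+z|-|\eta|-|z|,$$

$$
\mathcal D(z):=\int q\bigl(|z|+\psi(z)\bigr)-\pi\cdot z\,dx\ge0,\qquad[\psi(z)]\le C_*[z]+C_1\mathcal D(z).
$$

*Here $C_*$ is an absolute constant, and $C_1$ is independent of $\varepsilon$ and $\vartheta$.*

*Proof.* Write

$$N=N_0b,\qquad T=-S_0b/\mathcal F=T_1e+T_2e^\perp,\qquad a^\pm=\tfrac12(T_1\pm\kappa N).$$

By (4.3), on $\overline B_1$ we have $a^\pm>0$ where $\pm T_2\ge0$, and $T_1>|N|$ where $T_2=0$. By compactness there is $\delta\in(0,1)$ such that, on $\overline B_{1+\delta}$,

$$
a^\pm\ge\delta\ \text{ where }\pm T_2\ge-2\delta,\qquad T_1\ge|N|\ \text{ where }|T_2|\le2\delta. \tag{4.7}
$$

Fix $M$ with $M\delta\ge1+\sup(|T|+|N|)$. Fix $\beta\in C_c^\infty(B_{1+\delta})$ with $0\le\beta\le1$ and $\beta=1$ on $\overline B_1$. Let $0<\varepsilon\le\delta$ and put $d^\pm=\max(\pm T_2-\varepsilon,0)$.

*Step 1: the forces in $B_3$.* On $B_3$ define

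$$
\begin{aligned}
g^\pm&=\beta\,(a^\pm+Md^\mp-M^{-1}d^\pm),\\
h^\pm&=\beta\,(M+M^{-1})d^\pm+(1-\beta)(|T|+1),\\
Q^\pm&=\beta\,d^\pm\bigl((M^{-1}-M)e\pm e^\perp\bigr)+\tfrac12(1-\beta)T,
\end{aligned}
$$

and set

$$q^\pm=g^\pm+h^\pm,\qquad\pi^\pm=\pm(g^\pm e+Q^\pm).$$

A direct computation gives

$$
\begin{aligned}
q^\pm&=\beta\bigl(a^\pm+M(d^++d^-)\bigr)+(1-\beta)(|T|+1),\\
\pi^+-\pi^-&=T-\beta\,(T_2-d^++d^-)\,e^\perp .
\end{aligned}
$$

Thus $q^+-q^-=\kappa N$ and $|\pi^+-\pi^--T|\le\varepsilon$. Let $\bar q=(q^++q^-)/2$, and define $p^\pm$ by (a).

We check the signs on the support of $\beta$, using (4.7).

- If $d^\pm>0$, then $d^\mp=0$ and $a^\pm\ge\delta\ge d^\pm/M$.
- If $d^\pm=0$, then either $a^\pm\ge\delta$ or $d^\mp\ge\delta$. In both cases $a^\pm+Md^\mp\ge\delta$.

Hence $g^\pm\ge0$ and $q^\pm\ge\delta$ on $B_3$. On $\overline B_1$ we have $2\bar q=T_1+2M(d^++d^-)\ge|N|$, by (4.7) and the choice of $M$. Since $N=0$ elsewhere, $p^\pm\ge0$. Finally, $(M-M^{-1})^2+1=(M+M^{-1})^2-3$, so

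$$
|Q^\pm|\le(1-c_M)h^\pm \tag{4.8}
$$

with $c_M>0$ depending only on $M$.

*Step 2: the displacements.* Let

$$\zeta=\min\Bigl(1,\max\Bigl(0,\frac{\varepsilon-T_2}{2\varepsilon}\Bigr)\Bigr),\qquad\eta^+=\zeta b,\qquad\eta^-=(\zeta-1)b.$$

Then $\eta^\pm=\pm|\eta^\pm|e$. Where $\eta^\pm\ne0$, we have $\beta=1$ and $d^\pm=0$, and hence $h^\pm=0$.

Put $p^*=q^+/s$ on $B_3$. By Lemma 4.2 there is $\tilde b\in C_c^\infty(\mathbb R^2)^2$ such that $(S_0\tilde b,N_0\tilde b)$ is within $\varepsilon$ of $(\mathcal F\pi^+,\,p^*-p^+)$ in $L^2(B_3)$. Set $\eta^*=\eta^++\tilde b$.

*Step 3: the forces outside $B_3$.* Choose $R>3$ such that $B_R$ contains the support of $\tilde b$, and such that $S_0b$ and $S_0\tilde b$ have $L^{4/3}$ norm at most $\varepsilon$ outside $B_R$. For $3\le|x|<R$, define

$$
\pi^+=S_0\tilde b/\mathcal F,\qquad\pi^-=\pi^+-T,
$$

$$
p^\pm=q^\pm=\bar q=|N_0\tilde b|+\frac{|\pi^+|+|\pi^-|}{s},\qquad p^*=\bar q+N_0\tilde b .
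$$

Set all these functions to zero outside $B_R$. Properties (a) and (b) now hold.

*Step 4: proof of (c).* For $(\eta^*,0,0)$, take $\psi(z)=-2\beta_0(\cdot/R)|z|$. The pointwise inequality is the triangle inequality, we have $\mathcal D=0$, and (4.6) gives the bound.

For the other triples, $q=q^\pm$ on $B_3$. Outside $B_3$ we have $q=(1-\vartheta)\bar q+\vartheta sp^*\ge|\pi^\pm|$. Let $\theta=h^\pm/q^\pm$ on $B_3$ and $\theta=1$ elsewhere. Then $0\le\theta\le1$ and $\theta=1$ outside $B_2$. Since $q^\pm\ge\delta$ on $B_3$, the Lipschitz constant of $\theta$ is bounded independently of $\varepsilon$. Take

$$
\psi(z)=-(1-\theta)\bigl(|z|\mp e\cdot z\bigr).
$$

Where $\eta^\pm\ne0$, we have $\theta=0$ and $|\eta^\pm+z|-|\eta^\pm|\ge\pm e\cdot z$. Elsewhere it suffices that $\psi(z)\le0$. This proves the pointwise inequality.

The integrand of $\mathcal D(z)$ is nonnegative outside $B_3$. On $B_3$ it equals $h^\pm|z|\mp Q^\pm\cdot z$. By (4.8),

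$$
\mathcal D(z)\ge c_M\int_{B_3}h^\pm|z|\,dx\ge c_M\delta\int_{B_3}\theta|z|\,dx .
$$

Let $w=\beta_0(|z|\mp e\cdot z)$, so that $\psi(z)=\theta w-w$. Apply (4.6), and then (4.5) with the multiplier $e-e_1$. The bound on $e$ in Lemma 4.1 gives $[w]\le C[z]$ with an absolute constant. Lemma 4.3 now yields

$$
[\psi(z)]\le3[w]+2C_L\int_{B_3}\theta|z|\,dx\le C_*[z]+C_1\mathcal D(z).\qquad∎
$$

## 5. Divergence of the method of successive approximations

Choose coordinates in which, near the origin, $\Omega=\{x_3>G(x_1,x_2)\}$ with $G\in C^{1,1}$, $G(0)=0$ and $\nabla G(0)=0$. Let $\Psi(x)=x+G(x_1,x_2)e_3$. Let $\mathcal R(x_1,x_2)$ be a Lipschitz field of rotations with $\mathcal R(0)=I$ that maps $-e_3$ to the outer normal. Fix a smooth cutoff $\beta_*\ge0$ that is supported in this chart and equals one near the origin.

For $v\in V$ and $\rho>0$, define

$$
(J_\rho v)(x)=\rho^{1/2}\bigl(\beta_*\,\mathcal R^\top v\circ\Psi\bigr)(\rho x),\qquad x\in\mathbb R_+^3 .
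$$

For scalar functions we omit $\mathcal R^\top$, and we use the same notation for traces. The map $J_\rho$ takes tangential fields to fields with values in $\mathbb R^2$, and $J_\rho|z|=|J_\rho z|$. By scale invariance and the trace theorem,

$$
\|\nabla J_\rho v\|_{L^2}\le C\|v\|_V,\qquad[J_\rho w]+\|J_\rho w\|_{L^4}\le C\|w\|_W .
$$

We transfer displacements and forces from the plane to $\Gamma$ as follows.

- Let $w\in H^{1/2}(\mathbb R^2)$ be a compactly supported function or planar field. For small $\rho$, let $w_\rho$ be the function or tangential field on $\Gamma$, supported near the origin, with $J_\rho w_\rho=w$. Then $\|w_\rho\|\le C[w]$.
- For a function $p$ or a planar field $\pi$ in $L^{4/3}(\mathbb R^2)$, define $\langle p^\rho,w\rangle=\int p\,J_\rho w\,dx$ and $\langle\pi^\rho,\xi\rangle=\int\pi\cdot J_\rho\xi_t\,dx$. Their norms are at most $C$ times the $L^{4/3}$ norms.

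These constants depend only on the body and the chart.

**Lemma 5.1.** *For $b\in C_c^\infty(\mathbb R^2)^2$,*

$$\|Sb_\rho-(S_0b)^\rho+(N_0b)^\rho\nu\|_{\Lambda^*}\to0\qquad\text{as }\rho\to0.$$

*Proof.* Let $v$ be the half-space solution from Section 4, and let $\varepsilon>0$. Since $v\in L^6$ and $\nabla v\in L^2$, a cutoff at a large radius gives $\tilde v$ with bounded support, the same trace, and $\|\nabla(v-\tilde v)\|_{L^2}\le\varepsilon$.

For small $\rho$, let $\tilde v_\rho\in V$ be supported near the origin with $J_\rho\tilde v_\rho=\tilde v$. On its support, $\nabla\Psi$ and $\mathcal R$ equal $I+O(\rho)$, and $\nabla\mathcal R$ is bounded. A change of variables and the embedding $V\subset L^6$ give

$$
\Bigl|\langle A\tilde v_\rho,w\rangle-\int_{\mathbb R_+^3}\sigma(v):\nabla J_\rho w\,dx\Bigr|\le\bigl(C(\tilde v)\rho+C\varepsilon\bigr)\|w\|_V\qquad\text{for all }w\in V.
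$$

Take $w=E\xi$. Since $\tilde v_\rho$ has trace $b_\rho$, the first term is $\langle Sb_\rho,\xi\rangle$. By Green's formula and (4.1), the integral is $\langle(S_0b)^\rho-(N_0b)^\rho\nu,\xi\rangle$. Let $\rho\to0$ and then $\varepsilon\to0$. ∎

We can now combine Theorems 2.3, 3.3 and 4.4.

**Corollary 5.2.** *Let Assumption 3.1 hold. There is $\mathcal F_0>0$, depending only on $\Omega,\Gamma_D,\Gamma,\lambda$ and $\mu$, such that the following holds for every $\mathcal F\in(0,\mathcal F_0)$.*

1. *For every $s\in(0,1]$ and every $q^0\in W_+^*$, there is an open dense set of loads $f\in V^*$ on which the method of successive approximations diverges. For these loads $(u^n)$ has no weak limit in $V$, and*
$$\inf_{n\ge1}\|u^{n+1}-u^n\|_V>0.$$
2. *Problem (1.1) has a weak solution for every $f\in V^*$. For each $\ell\in\mathbb N$, it has at least $\ell$ weak solutions on an open dense set of loads. On a residual set of loads it has a continuum of weak solutions.*
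3. *Let $B\subset\Omega$ be an open ball and let $f_0\in V^*$. Each of the open dense sets above contains $f_0+g$ for some body force $g\in C_c^\infty(B)^3$.*

*Proof.* For the first statement take $\kappa=-s/(2-s)$. For the second take $\kappa=s=1$. Apply Theorem 4.4, and transfer all its objects to $\Gamma$ along a sequence $\rho_j\to0$. We denote the transferred objects by a subscript $j$. They are bounded in the norms required by Theorem 3.3, and their supports shrink to the origin.

For each triple in Theorem 4.4(c), put $\psi_j(z)=\bigl(\psi(J_{\rho_j}z)\bigr)_{\rho_j}$. Then (3.3) holds, and $\mathcal D_j(z)=\mathcal D(J_{\rho_j}z)\ge0$. Moreover,

$$
\|\psi_j(z)\|_W\le C_0\|z\|_\Lambda+CC_1\mathcal D_j(z).
$$

Since $C_*$ is absolute, $C_0$ depends only on the body. Let $\mathcal F_0\le\mathcal F_1$ be given by Theorem 3.3 for this $C_0$. In particular, $\mathcal F_0$ does not depend on $s$ or $q^0$.

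Testing $p_j^+-p_j^-=(N_0b)^{\rho_j}$ with $(N_0b)_{\rho_j}$ gives

$$
\|p_j^+-p_j^-\|_{W^*}\ge c\,\frac{\|N_0b\|_{L^2}^2}{[N_0b]}=:d_0>0 .
$$

Neither $C_1$ nor $d_0$ depends on $\varepsilon$. We may therefore first fix $r>0$ with $2r<d_0$ and $2rCC_1\le1$. This gives (3.4). Now set

$$
\chi_j=S\eta_j^++p_j^+\nu+\mathcal F\pi_j^+ .
$$

By Lemma 5.1 and Theorem 4.4(a) and (b),

$$
\limsup\|\chi_j-S\eta_j^--p_j^-\nu-\mathcal F\pi_j^-\|\le C\varepsilon,\qquad\limsup\|\chi_j-S\eta_j^*-p_j^*\nu\|\le C\varepsilon .
$$

Fix $\varepsilon$ so small that $C\varepsilon\le\mathcal Fr$. Then (3.5) holds in all cases. By Theorem 3.3, the sequence $(\chi_j)$ locks $(0)$ to $(p_j^*)$, and it locks $\bigl(q_j^\pm+\vartheta(sp_j^*-q_j^+)\bigr)$ to $(p_j^\pm)$ for every $\vartheta\in[0,1]$.

If $\kappa=-s/(2-s)$, then $(1-s)\kappa+s=-\kappa$. Hence $(1-s)q_j^\pm+sp_j^\pm=q_j^\mp$, and Theorem 2.3(a) applies. For a fixed load, $p^n$ is a continuous affine function of $u^n$, so the conclusions for $p^n$ carry over to $u^n$. If $\kappa=1$, then $q_j^\pm=p_j^\pm$, and Theorem 2.3(b) applies.

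We have so far obtained open dense and residual sets in $\Lambda^*$. The map $E^*:V^*\to\Lambda^*$ is bounded and surjective, and hence open. The preimages of these sets are therefore open dense and residual in $V^*$. This proves the first two statements.

For the third, it suffices to show that $E^*C_c^\infty(B)^3$ is dense in $\Lambda^*$. If $\xi\in\Lambda$ annihilates this set, then $E\xi=0$ in $B$. The field $E\xi$ solves the homogeneous Lamé system and is therefore analytic in $\Omega$. Thus $E\xi=0$ and $\xi=0$. ∎

**Remark 5.3.** By Baire's theorem, there is a residual set of loads on which the method diverges simultaneously for all rational $s\in(0,1]$ and any given countable family of initial guesses. Relaxation parameters that vary with $n$ are not covered by our result.

**Remark 5.4.** Take a load from Corollary 5.2(1), and any discretization whose iterates satisfy $u_h^n\to u^n$ in $V$ as $h\to0$, for each fixed $n$. Fix a tolerance below $\inf_{n\ge1}\|u^{n+1}-u^n\|_V$. The first $n\ge1$ for which $\|u_h^{n+1}-u_h^n\|_V$ falls below this tolerance, if there is one, tends to infinity as $h\to0$. No such discretization can therefore have mesh-independent convergence for all smooth loads, however small the friction coefficient is.

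## References

[1] P. Ballard, *A counter-example to uniqueness in quasi-static elastic contact problems with small friction*, Internat. J. Engrg. Sci. 37 (1999), 163–178.

[2] P. Ballard and F. Iurlano, *Existence results for the time-incremental elastic contact problem with Coulomb friction in 2D*, arXiv:2303.16298.

[3] H. Brezis and E. Lieb, *A relation between pointwise convergence of functions and convergence of functionals*, Proc. Amer. Math. Soc. 88 (1983), 486–490.

[4] K. Deimling, *Nonlinear Functional Analysis*, Springer, 1985.

[5] S. Dipierro, O. Savin and E. Valdinoci, *All functions are locally $s$-harmonic up to a small error*, J. Eur. Math. Soc. 19 (2017), 957–966.

[6] G. Duvaut and J.-L. Lions, *Les inéquations en mécanique et en physique*, Dunod, 1972.

[7] C. Eck and J. Jarušek, *Existence results for the static contact problem with Coulomb friction*, Math. Models Methods Appl. Sci. 8 (1998), 445–468.

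[8] C. Eck and B. Wohlmuth, *Convergence of a contact-Neumann iteration for the solution of two-body contact problems*, Math. Models Methods Appl. Sci. 13 (2003), 1103–1118.

[9] E. Engström, *Convergence of the Dirichlet–Neumann method for semilinear elliptic equations*, arXiv:2410.14339.

[10] T. Ghosh, M. Salo and G. Uhlmann, *The Calderón problem for the fractional Schrödinger equation*, Anal. PDE 13 (2020), 455–475.

[11] J. Haslinger, *Approximation of the Signorini problem with friction, obeying the Coulomb law*, Math. Methods Appl. Sci. 5 (1983), 422–437.

[12] J. Haslinger, Z. Dostál and R. Kučera, *On a splitting type algorithm for the numerical realization of contact problems with Coulomb friction*, Comput. Methods Appl. Mech. Engrg. 191 (2002), 2261–2281.

[13] P. Hild, *An example of nonuniqueness for the continuous static unilateral contact model with Coulomb friction*, C. R. Math. Acad. Sci. Paris 337 (2003), 685–688.

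[14] A. S. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.

[15] R. Krause and B. Wohlmuth, *A Dirichlet–Neumann type algorithm for contact problems with friction*, Comput. Vis. Sci. 5 (2002), 139–148.

[16] P. Laborde and Y. Renard, *Fixed point strategies for elastostatic frictional contact problems*, Math. Methods Appl. Sci. 31 (2008), 415–441.

[17] J. Nečas, J. Jarušek and J. Haslinger, *On the solution of the variational inequality to the Signorini problem with small friction*, Boll. Un. Mat. Ital. B (5) 17 (1980), 796–811.

[18] P. D. Panagiotopoulos, *A nonlinear programming approach to the unilateral contact-, and friction-boundary value problem in the theory of elasticity*, Ing.-Arch. 44 (1975), 421–432.

[19] Y. Renard, *A uniqueness criterion for the Signorini problem with Coulomb friction*, SIAM J. Math. Anal. 38 (2006), 452–467.
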